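\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\UU}{\mathcal U}
\newcommand{\Scal}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\U}{\mathsf U}
\newcommand{\Hp}{H^1_{\mathrm{par}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
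\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ham}{Ham}

\begin{document}

\title[Mapping class group action]
{The mapping class group action on relative character varieties of compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Sigma$ be a compact oriented surface with boundary and $K$ a compact connected Lie group.
When $\Sigma$ has positive genus, we prove that its mapping class group is ergodic on every component of every relative $K$-character variety.
This settles Goldman's conjecture in positive genus.
In genus zero we prove the same for four or more regular boundary classes, and show by an example that regularity cannot be omitted.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Sigma=\Sigma_{g,n}$ be a compact connected oriented surface of genus $g$ with $n\geq1$ boundary circles.
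Write $\pi$ for its fundamental group, and $\Gamma$ for the group of isotopy classes of homeomorphisms that restrict to the identity on $\partial\Sigma$.

Take a compact connected Lie group $K$ and conjugacy classes $\CC=(\CC_1,\dots,\CC_n)$ in $K$.
The homomorphisms $\pi\to K$ that send the $i$th boundary loop into $\CC_i$ form a compact real algebraic set $\Hom_\CC(\pi,K)$.
Its quotient by conjugation is the \emph{relative character variety}
\[
\M_\CC(K):=\Hom_\CC(\pi,K)/K.
\]
Each connected component has a dense open symplectic stratum, whose Liouville measure is finite and $\Gamma$-invariant.

Goldman \cite{Go97} conjectured that $\Gamma$ is ergodic on each component, and proved it when $K$ is locally a product of copies of $\SU(2)$ and $\U(1)$.
A second proof for $\SU(2)$ is in \cite{GX11}.
Pickrell and Xia \cite{PX02,PX03} proved the conjecture for $g\geq2$.
On the one-holed torus they obtained it for almost every boundary class, and this is still the form used in recent work \cite{Ba26}.
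Goldman, Lawton and Xia \cite{GLX} treated every boundary class on the one-holed torus for $K=\SU(3)$.
We prove the conjecture in all cases of positive genus, and for generic classes in genus zero.

\begin{thm}\label{thm:main}
Let $K$ be a compact connected Lie group. Suppose that either
\begin{enumerate}
\item $g\geq1$ and the classes $\CC_i$ are arbitrary, or
\item $g=0$, $n\geq4$ and the classes $\CC_i$ are regular.
\end{enumerate}
Then $\Gamma$ acts ergodically on each connected component of $\M_\CC(K)$.
\end{thm}

Applied to $K\times K$, the theorem shows that the action is weakly mixing. Hence every subgroup of finite index in $\Gamma$ is ergodic too.

For a pair of pants the action is trivial, so the conjecture has an obvious exception in higher rank.
A central boundary class reduces a four-holed sphere to that case.
The conjecture also fails when there is no such reason.

\begin{thm}\label{thm:example}
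Let $\Sigma=\Sigma_{0,4}$ and $K=\SU(6)$.
There are four noncentral classes for which $\M_\CC(K)$ contains irreducible representations, has dimension two, and is fixed pointwise by $\Gamma$.
\end{thm}

We do not determine which nonregular classes give ergodic actions in genus zero.

The proof of Theorem~\ref{thm:main} begins as in \cite{GX11,GLX}: a function invariant under a Dehn twist is invariant under Goldman's twist flows.
Those papers then use generators of the coordinate ring to show that the flows are transitive.
We use Hodge theory instead, in three steps.
First, if the action is not ergodic, it preserves a semialgebraic hypersurface $H$ (Section~\ref{sec:flows}).
Second, each complex structure on $\Sigma$ gives a metric on the character variety, and the volume of $H$ is a plurisubharmonic function of slow growth on the moduli space of curves.
It is therefore constant, which forces the Hodge decomposition of each conormal vector of $H$ to be independent of the complex structure (Section~\ref{sec:hodge}).
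Third, we pinch a curve, and show by Hecke modifications at the node that no hypersurface has this property (Sections~\ref{sec:pinch}, \ref{sec:parahoric} and~\ref{sec:erg}).

The second step adapts the proof of the theorem of the fixed part \cite{Sc73}, and uses a variational formula of Forni \cite{Fo02}.
Period maps of unitary local systems were applied to mapping class group orbits by Landesman and Litt \cite{LL24}.
The pinching computation is in the tradition of the plumbing formulas for abelian differentials \cite{Ya80}.
The example in Theorem~\ref{thm:example} comes from Katz's middle convolution \cite{Ka96}.

\section*{Notation and terminology}

The Lie algebra of $K$ is $\fk$, and the complexifications are $G$ and $\g$.
We fix an invariant inner product $\la\ ,\ \ra$ on $\fk$ and extend it complex bilinearly to $\g$.
Let $T$ be a maximal torus, $\ft$ its Lie algebra and $r$ its dimension.
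An element is \emph{regular} if its centralizer has dimension $r$.
A representation into a semisimple group is \emph{irreducible} if its centralizer is finite.

For $K$ simple and simply connected, the simple affine roots $\alpha_0,\dots,\alpha_r$ are affine functions on $\ft$, and the \emph{alcove} is the simplex on which they are nonnegative.
Each conjugacy class contains $\exp\mu$ for exactly one $\mu$ in the alcove, called its \emph{weight}.
The class is regular exactly when $\mu$ is an interior point.
The weight of the inverse class is $\mu^*$, and the involution $i\mapsto i^*$ is defined by $\alpha_{i^*}(\mu^*)=\alpha_i(\mu)$.
For a product of simple groups we take the product of the alcoves.

A \emph{hypersurface} is a nonempty smooth submanifold of real codimension one.
If $H=\{f=0\}$ locally in a symplectic manifold, with $df\neq0$, the multiples of the Hamiltonian vector $\Ham(f)$ at points of $H$ are its \emph{characteristic vectors}.
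We use the basic theory of semialgebraic sets \cite{BCR98} without comment.

\section{Character varieties and the mapping class group}\label{sec:char}

Let $K$ be simply connected and let $M=\M_\CC(K)$ be nonempty.
Then $M$ is connected \cite[Theorem~7.2]{AMM98}.
The classes whose centralizer is of the smallest type form a connected, open and dense subset $M^\circ$.
It is a real analytic symplectic manifold of finite volume; see \cite{GHJW97} and \cite[Theorem~5.9]{SL91}.

Write $\fk_\rho$ for the adjoint local system of $\rho$, and $\Hp$ for the classes in $H^1$ that vanish on the boundary.
These are the classes represented by closed forms with compact support in the interior.
If $M$ contains an irreducible representation, then for $[\rho]\in M^\circ$
\[
T_{[\rho]}M^\circ=\Hp(\Sigma,\fk_\rho),\qquad \omega(u,u')=\int_\Sigma\la u\wedge u'\ra .
\]
For an orthogonal local system $\mathbb W$ of rank $d$ on a connected surface of genus $h$, with boundary holonomies $c_j$, the Euler characteristic gives
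\begin{equation}\label{eq:dim}
\dim\Hp(\mathbb W)=(2h-2)d+\sum_j\rank(1-c_j)+2\dim H^0(\mathbb W).
\end{equation}

In Section~\ref{sec:erg} we reduce Theorem~\ref{thm:main} to the following situation, which is assumed in Sections~\ref{sec:dehn}--\ref{sec:parahoric}.

\medskip
\noindent\textbf{Hypothesis (H).}
\emph{Condition (1) or (2) of Theorem~\ref{thm:main} holds.
The group $K$ is a product of simply connected simple groups $K_j$.
Each factor $M_j$ of $M=\prod M_j$ contains an irreducible representation and has positive dimension.}
\medskip

Let $\Scal$ be the set of nonseparating simple closed curves if $g\geq1$, and the set of essential nonperipheral simple closed curves if $g=0$.
Boundary twists act trivially on $M$, and modulo these the Dehn twists $\tau_\gamma$, $\gamma\in\Scal$, generate $\Gamma$ \cite[\S4.4]{FM12}.

\section{The Dehn twists}\label{sec:dehn}

Fix $\gamma\in\Scal$, and let $\Sigma'$ be the surface obtained by cutting along $\gamma$.
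Let $[\rho]\in M^\circ$.
If $h\in K$ commutes with $\rho(\gamma)$, we may cut the flat bundle along $\gamma$ and reglue it by $h$.
Call the result $\rho^h$.
The Dehn twist is the case $h=\rho(\gamma)^{\pm1}$.

Let $\fl=H^0(\gamma,\fk_\rho)$ be the Lie algebra of the centralizer of $\rho(\gamma)$.
We identify it also with $H^1(\gamma,\fk_\rho)$.
For $\xi\in\fl$, the velocity $t_\xi$ of the path $\rho^{\exp s\xi}$ is called a \emph{twist class}.
By Goldman's formula \cite{Go86}, with a suitable choice of sign,
\begin{equation}\label{eq:dual}
\omega(t_\xi,u)=\la\xi,u|_\gamma\ra .
\end{equation}
A flat section $\eta$ over $\Sigma'$ has boundary values $\eta_\pm\in\fl$ on the two sides of $\gamma$.
Since $\rho$ is irreducible, the Mayer--Vietoris sequence reads
\begin{equation}\label{eq:MV}
0\to H^0(\Sigma',\fk_\rho)\xrightarrow{\ \eta_+-\eta_-\ }\fl\xrightarrow{\ t_\xi\ }H^1(\Sigma,\fk_\rho)\to H^1(\Sigma',\fk_\rho).
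\end{equation}
Extension by zero shows that the tangent vectors with $u|_\gamma=0$ map onto $\Hp(\Sigma',\fk_\rho)$.

\subsection{Regularity}

\begin{lem}\label{lem:nonregular}
If $\rho(\gamma)$ is not regular, then $t_\xi\neq0$ for some $\xi\in\fl':=[\fl,\fl]$.
\end{lem}

\begin{proof}
The algebra $\fl'$ is semisimple and nonzero.
Suppose the lemma fails. Then every element of $\fl'$ has the form $\eta_+-\eta_-$.

If $g=0$, each component of $\Sigma'$ has a regular boundary holonomy, so its flat sections form an abelian algebra.
Projecting to $\fl'$ writes $\fl'$ as a sum of two abelian subalgebras.
This is impossible, since $\dim\fl'\geq3\rank\fl'$.

If $g\geq1$, then $\Sigma'$ is connected and $|\eta_+|=|\eta_-|$.
The sections $\eta$ with $\eta_+-\eta_-\in\fl'$ form a subalgebra.
For such $\eta$ the central components of $\eta_\pm$ agree, so their components $\eta'_\pm$ in $\fl'$ have equal length.
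Thus the pairs $(\eta'_+,\eta'_-)$ form a subalgebra of $\fl'\oplus\fl'$ that injects into both factors and has dimension at least $\dim\fl'$.
It is the graph of an automorphism $\varphi$ of $\fl'$ with $1-\varphi$ surjective.
But every automorphism of a nonzero semisimple Lie algebra fixes a nonzero vector \cite{BM55}.
\end{proof}

Let $M_\gamma\subset M^\circ$ be the open set on which $\rho(\gamma)$ is regular.

\begin{cor}\label{cor:regular}
The set $M_\gamma$ is dense and conull.
A hypersurface disjoint from $M_\gamma$ has a nonzero characteristic vector that is a twist class.
\end{cor}

\begin{proof}
A submanifold disjoint from $M_\gamma$ has an open subset on which the weight of $\rho(\gamma)$ stays in one open face of the alcove.
There its tangent vectors $u$ have $u|_\gamma$ in the center of $\fl$.
By \eqref{eq:dual}, they are $\omega$-orthogonal to the nonzero class $t_\xi$ of Lemma~\ref{lem:nonregular}.
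So the submanifold is not open, and if it is a hypersurface then $t_\xi$ is characteristic.
A semialgebraic set with empty interior is null.
\end{proof}

\subsection{The torus action}

On $M_\gamma$, let $\mu$ be the weight of $\rho(\gamma)$.
Regluing defines an action of $T$ on $M_\gamma$ with moment map $\mu$, and $\tau_\gamma$ acts on each orbit as translation by $\exp(\pm\mu)$.
By \eqref{eq:dual} and \eqref{eq:MV}, the map $\mu$ is a submersion exactly where $H^0(\Sigma',\fk_\rho)=0$, and this is also where $T$ acts locally freely.
Call this set $M'_\gamma$.

\begin{lem}\label{lem:free}
The set $M_\gamma\setminus M'_\gamma$ is a countable union of submanifolds of codimension at least two.
\end{lem}

\begin{proof}
We may assume that $K$ is simple.
The set in question is the union of the fixed sets of the circles in $T$.
Their components are symplectic submanifolds, so it suffices to show that none is open.

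Otherwise there is an open set on which $\dim H^0(\Sigma',\fk_\rho)$ is constant and positive.
There $\mu$ has constant rank.
Choose a component $\Sigma_1$ of $\Sigma'$ that carries a nonzero flat section.
The identity component $S$ of the centralizer of $\rho|_{\Sigma_1}$ is a subtorus of the centralizer of $\rho(\gamma)$.
Move $\rho$ in a fiber of $\mu$, keeping $\rho(\gamma)$ fixed.
By semicontinuity the dimension of $S$ is locally constant, and hence so is $S$.
So $\rho|_{\Sigma_1}$ stays in the centralizer of $S$.

Let $\mathbb W\subset\fk_\rho|_{\Sigma_1}$ be the orthogonal complement of the $S$-invariants, and let $d>0$ be its rank.
The tangent space of the fiber maps onto $\Hp(\Sigma',\fk_\rho)$, so $\Hp(\Sigma_1,\mathbb W)=0$.
A regular holonomy fixes no nonzero vector of $\mathbb W$.

If $g=0$, then $\Sigma_1$ has at least three regular boundary holonomies, and \eqref{eq:dim} gives $\dim\Hp(\Sigma_1,\mathbb W)\geq d$, a contradiction.
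If $g\geq1$, it gives
\[
0\geq(2g-2)d+\sum_{i=1}^n\rank(1-c_i|_{\mathbb W}),
\]
where $c_i\in\CC_i$ are the boundary holonomies.
So $g=1$ and each $c_i$ is trivial on $\mathbb W$.
The fiber of $\mathbb W$ generates a nonzero ideal, hence all of $\fk$, so each $c_i$ is central.
Then $\dim M=0$ by \eqref{eq:dim}, contrary to (H).
\end{proof}

\section{Hamiltonian flows and invariant hypersurfaces}\label{sec:flows}

Invariant polynomials embed $M$ in a Euclidean space as a compact semialgebraic set, with $M^\circ$ an analytic submanifold.
Put $D=\dim M^\circ$.
As $M^\circ$ is connected, the polynomial functions on it form an integral domain, and $\Gamma$ acts on this domain.

\begin{prop}\label{prop:hypersurface}
If $\Gamma$ is not ergodic, then $M^\circ$ contains a $\Gamma$-invariant hypersurface that lies in a semialgebraic set of dimension $D-1$.
\end{prop}

\begin{proof}
Let $A$ be an invariant measurable set, neither null nor conull.

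\emph{The flows.}
Let $\gamma\in\Scal$.
By Corollary~\ref{cor:regular} and Lemma~\ref{lem:free}, $\mu$ is a submersion almost everywhere.
So $\exp\mu$ generates a dense subgroup of $T$ almost everywhere, and $\tau_\gamma$ is ergodic on almost every $T$-orbit.
Hence $A$ is $T$-invariant up to null sets.

Let $\chi$ run through the real and imaginary parts of the fundamental characters of $K$.
The Hamiltonian flow of $\chi(\rho(\gamma))$ reglues by $\exp(s\nabla\chi(\rho(\gamma)))$ \cite{Go86}.
These commuting flows form an analytic action $\phi^\gamma$ of some $\R^m$ on $M^\circ$.
At a regular element the gradients span the Lie algebra of the centralizer, so the orbits of $\phi^\gamma$ in $M_\gamma$ are the $T$-orbits.

For a sequence $\sigma=(\gamma_1,\dots,\gamma_k)$ in $\Scal$, define
\begin{align*}
\Theta_\sigma:M^\circ\times\R^{mk}&\longrightarrow M^\circ\times M^\circ\\
(x,s)&\longmapsto\big(x,\ \phi^{\gamma_k}_{s_k}\cdots\phi^{\gamma_1}_{s_1}(x)\big).
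\end{align*}
Let $O_\sigma$ be the dense open set of $(x,s)$ for which each $\phi^{\gamma_j}$ is applied to a point of $M_{\gamma_j}$.
The set $R_\sigma=\Theta_\sigma(O_\sigma)$ is semialgebraic, being the composite of the relations
\[
\{([\rho],[\rho^h]):\rho(\gamma_j)\text{ is regular and commutes with }h\}.
\]
Its Zariski closure $Y_\sigma$ equals that of the whole image of $\Theta_\sigma$.
It is irreducible, because $\Theta_\sigma$ is analytic with connected domain.
The sets $Y_\sigma$ increase when terms are added to $\sigma$, so one of them, say $Y=Y_\sigma$, contains all the others.
In particular $Y$ contains the graph of every element of $\Gamma$.

We now find a semialgebraic set $\Omega$, neither null nor conull, that is invariant up to null sets.

\emph{The case $\dim Y<2D$.}
We use Artin's argument; compare \cite[\S2]{KPS03}.
Some polynomial vanishes on $Y$ but not on $M^\circ\times M^\circ$.
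This gives a relation
\[
\sum_{i=1}^l f_i\cdot(g_i\circ\varphi)=0\qquad\text{for all }\varphi\in\Gamma,
\]
with $g_i$ linearly independent polynomial functions and $f_i$ nonzero rational functions.
Choose such a relation with $l$ minimal and $f_1=1$.
Composing it with $\psi\in\Gamma$ and subtracting gives a shorter relation with coefficients $f_i\circ\psi-f_i$.
So every $f_i$ is invariant.
The case $\varphi=1$ shows that some $f_i$ is not constant.
Take $\Omega=\{f_i>c\}$ for a suitable constant $c$.

\emph{The case $\dim Y=2D$.}
Now $\dim R_\sigma=2D$.
By Sard's theorem and analyticity, $\Theta_\sigma$ is a submersion on a dense open set.
Let $U$ be the interior of the set of $x$ over which the fiber of $R_\sigma$ has dimension $D$.
Then $U$ is semialgebraic and dense.
For $x\in U$, Sard's theorem gives $s$ such that $\Theta_\sigma$ is a submersion at $(x,s)$.
The flows preserve $A$ up to null sets, so $1_A(x')=1_A(y')$ for almost all $(x',y')$ near $\Theta_\sigma(x,s)$.
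Thus $1_A$ is almost everywhere constant near $x$.
Up to a null set, $A$ is therefore a union $\Omega$ of some of the finitely many components of $U$.

\emph{The hypersurface.}
The interior in $M^\circ$ of the closure of $\Omega$ is invariant, nonempty and not dense.
Its frontier is an invariant semialgebraic set that disconnects $M^\circ$, so it has dimension $D-1$.
Take the set of points near which this frontier is a smooth hypersurface.
\end{proof}

\section{The Hodge norm}\label{sec:hodge}

\subsection{Harmonic forms}

Let $\mathcal T$ be the Teichm\"uller space of complex structures $X$ on the interior of $\Sigma$ in which each end is a puncture.
Let $F_X$ be the space of square-integrable holomorphic $1$-forms on $X$ with values in $\g_\rho$.
We use the Hodge theory of unitary local systems on curves \cite{Zu79,Ti87}.
It says that taking cohomology classes gives
\[
\Hp(\Sigma,\g_\rho)=F_X\oplus\overline{F_X}.
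\]
Thus a real class $u$ is represented by $\Phi+\overline\Phi$ for a unique $\Phi\in F_X$.
The $L^2$ norm of this form is the \emph{Hodge norm} $\|u\|_X$.
It is the infimum of the $L^2$ norms of the closed compactly supported representatives of $u$.
The Hodge norms define a Riemannian metric on $M^\circ$ that is compatible with $\omega$.
Its volume form is therefore the Liouville form, whatever $X$ may be.

The subspace $F_X$ is a positive Lagrangian subspace.
It depends holomorphically on $X$, since it is the space of sections of a holomorphic family of vector bundles on the compactified curves and its dimension is constant; see also \cite[\S\S4--5]{LL24}.

\begin{defin}
A class $u\in\Hp(\Sigma,\fk_\rho)$ is \emph{rigid} if its component in $F_X$, as a cohomology class, does not depend on $X\in\mathcal T$.
\end{defin}

The following computation is a form of the one in \cite{Fo02}.

\begin{lem}\label{lem:psh}
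For $u\neq0$ the function $X\mapsto\|u\|_X$ is plurisubharmonic.
If it is pluriharmonic, then $u$ is rigid.
\end{lem}

\begin{proof}
Let $X_t$ be a holomorphic disc in $\mathcal T$, and identify $F_{X_0}$ isometrically with $\C^d$.
Then $F_{X_t}$ is the graph of a symmetric matrix $Z=Z(t):F_{X_0}\to\overline{F_{X_0}}$, which is holomorphic in $t$ and vanishes at $0$.
Let $y\in\C^d$ and $x+Zx$ be the components of $u$ in $F_{X_0}$ and $F_{X_t}$.
Then $y=x+\overline Z\overline x$, so
\[
x=y-\overline Z\overline y+\overline ZZy+O(|t|^3).
\]
Up to a constant factor,
\[
\|u\|^2_{X_t}=|x|^2-|Zx|^2=|y|^2-2\operatorname{Re}(y^{\mathsf T}Zy)+2|Zy|^2+O(|t|^3).
\]
With $Z'=Z'(0)$, it follows that at $t=0$
\[
\partial_t\partial_{\bar t}\|u\|=\frac{|Z'y|^2}{|y|}-\frac{|y^{\mathsf T}Z'y|^2}{4|y|^3}\geq\frac{3|Z'y|^2}{4|y|}.
\]
If the left side vanishes, then $Z'y=0$.
In that case $x+Zx=y+Zy-\overline Z\overline y+O(|t|^2)$ has zero derivative at $t=0$.
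As $\mathcal T$ is connected, the lemma follows.
\end{proof}

\subsection{The volume of an invariant hypersurface}

\begin{prop}\label{prop:rigid}
Let $H$ be a hypersurface as in Proposition~\ref{prop:hypersurface}.
Then every characteristic vector of $H$ is rigid.
\end{prop}

\begin{proof}
Let $P(X)$ be the volume of $H$ in the Hodge metric of $X$.
This is a positive $\Gamma$-invariant function on $\mathcal T$.

We first show that $P(X)$ is finite.
Give $\Hom_\CC(\pi,K)\subset K^{2g+n}$ the induced metric.
A tangent vector $\dot\rho$ is a cocycle whose values on the generators are $O(|\dot\rho|)$.
On the $i$th boundary loop its value is $(1-\Ad c_i)\eta_i$ with $|\eta_i|=O(|\dot\rho|)$, because $c_i$ lies in a fixed conjugacy class.
A fixed partition of unity turns these data into a closed compactly supported representative.
Since the holonomy is orthogonal, we get $\|[\dot\rho]\|_X\leq C|\dot\rho|$ with $C$ independent of $\rho$.
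Now choose a semialgebraic section of $\Hom_\CC(\pi,K)\to M$ over a semialgebraic set of dimension $D-1$ containing $H$.
Its image is bounded and semialgebraic of dimension $D-1$, so it has finite $(D-1)$-dimensional volume \cite{YC04}.
The section is smooth off a set of smaller dimension. Hence $P(X)<\infty$.

Write $H=\{f=0\}$ locally, and let $m$ be the measure on $H$ obtained by dividing the Liouville form by $df$.
The Hodge volume element of $H$ is
\begin{equation}\label{eq:element}
\|\Ham(f)\|_X\,dm,
\end{equation}
and $m$ does not depend on $X$.
A $\kappa$-quasiconformal map changes the $L^2$ norm of a $1$-form by a factor of at most $\sqrt\kappa$.
So $\log P$ is $1$-Lipschitz for the Teichm\"uller metric $\frac12\log\kappa$.
By Lemma~\ref{lem:psh}, $P$ is plurisubharmonic.

The moduli space of $n$-pointed curves of genus $g$ has a finite cover that is a smooth connected quasi-projective variety.
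Any two points of the cover lie on the image of a smooth connected affine curve $B$, which we may take to be hyperbolic.
By Royden's theorem \cite{Ro71}, holomorphic maps from the disc to $\mathcal T$ do not increase distances, where the disc has curvature $-4$.
In a coordinate $t$ at a puncture of $B$, this gives
\[
P=O\big(\sqrt{\log(1/|t|)}\,\big).
\]
A subharmonic function that is $o(\log(1/|t|))$ extends subharmonically over $t=0$.
So $P$ is subharmonic on the compactification of $B$, and is constant on $B$.
Hence $P$ is constant on $\mathcal T$.

On each holomorphic disc, the integrands \eqref{eq:element} satisfy the submean inequality, and their integral satisfies it with equality.
So equality holds at almost every point of $H$, and by continuity at every point.
Thus $\|\Ham(f)\|_X$ is pluriharmonic at every point of $H$, and Lemma~\ref{lem:psh} applies.
\end{proof}

\section{Pinching a curve}\label{sec:pinch}

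Fix $\gamma\in\Scal$.
Let $X'$ be any complex structure on the interior of $\Sigma'$ in which each end is a puncture.
Let $p,p'$ be the two punctures coming from $\gamma$.
Choose coordinates $z,w$ at $p,p'$, defined near disjoint closed unit discs that contain no other puncture.
For $0<q<1$, remove the discs of radius $\sqrt q$ and glue by $zw=q$.
This gives a point $X_q\in\mathcal T$ containing the \emph{neck} $q\leq|z|\leq1$.

For $\theta\in\R$, let $V_\theta$ be the space of multivalued flat sections $e$ of $\g_\rho$ on the neck for which $ez^\theta$ is single valued.
It is an eigenspace of $\Ad\rho(\gamma)$, and $\la\ ,\ \ra$ pairs it perfectly with $V_{-\theta}$.
The exponents $\theta$ with $V_\theta\neq0$ form a discrete set.
Near $p$ and $p'$, a form $\Psi\in F_{X'}$ has expansions
\begin{equation}\label{eq:expansion}
\Psi=d\sum_{\theta>0}b_\theta z^\theta,\qquad
\Psi=d\sum_{\theta>0}b'_\theta w^\theta,
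\qquad b_\theta\in V_\theta,\quad b'_\theta\in V_{-\theta}.
\end{equation}
The \emph{order} of $\Psi$ at $p$ is the least $\theta$ with $b_\theta\neq0$, and similarly at $p'$.

\begin{prop}\label{prop:neck}
Let $u\neq0$ be rigid. Then $u|_\gamma=0$ and $u|_{\Sigma'}\neq0$.
Represent $u|_{\Sigma'}$ by $\Phi+\overline\Phi$ with $\Phi\in F_{X'}$.
Let $a_\theta,a'_\theta$ be the coefficients of $\Phi$, and let $\theta_0$ be the smaller of its orders at $p$ and $p'$.
Then
\begin{equation}\label{eq:relation}
\la a'_{\theta_0},b_{\theta_0}\ra+\la a_{\theta_0},b'_{\theta_0}\ra=0
\qquad\text{for every }\Psi\in F_{X'}.
\end{equation}
\end{prop}

\begin{proof}
Write $u=v+\overline v$, where $v$ is represented by $\Phi_q\in F_{X_q}$ for every $q$.
The squared $L^2$ norm of $\Phi_q$ is a fixed multiple of $\omega(v,\overline v)$, so it is constant.
The coefficient $c$ of $dz/z$ on the neck is determined by $v|_\gamma$, and it contributes a multiple of $|c|^2\log(1/q)$ to this squared norm.
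Hence $c=0$, so $v|_\gamma=0$ and $u|_\gamma=0$.
On the neck we may now write
\[
\Phi_q=d\sum_{\theta>0}\big(a_\theta(q)z^\theta+a'_\theta(q)w^\theta\big).
\]

As $q\to0$, a subsequence of $\Phi_q$ converges locally uniformly on $X'$.
The limit lies in $F_{X'}$ and represents $v|_{\Sigma'}$, so it is $\Phi$.

Let $X'_1$ be $X'$ with the two open unit discs removed.
On $X'_1$ we have $\Phi_q-\Phi=ds$ for a holomorphic section $s$.
It is bounded at the remaining punctures, because $ds$ is square integrable.
On the circle $|z|=1$,
\[
s=s_0+\sum_{\theta>0}\big((a_\theta(q)-a_\theta)z^\theta+q^\theta a'_\theta(q)z^{-\theta}\big)
\]
with $s_0$ flat, and there is a symmetric formula on $|w|=1$.

Write $a=(a_\theta,a'_\theta)_{\theta>0}$ and $|a|^2=\sum\theta(|a_\theta|^2+|a'_\theta|^2)$.
Let $Q$ multiply the terms of exponent $\theta$ by $q^\theta$.
By Stokes' theorem, the squared $L^2$ norm of $ds$ on $X'_1$ is a positive multiple of $|Qa(q)|^2-|a(q)-a|^2$.
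If $\epsilon$ is the least positive exponent, then
\[
|a(q)-a|\leq|Qa(q)|\leq|Qa|+q^\epsilon|a(q)-a|.
\]
So $|a(q)-a|\leq2|Qa|$ for small $q$.
If $a=0$, then $\Phi_q$ vanishes on the neck and $v=0$, which is false.
Hence $\Phi\neq0$, and so $u|_{\Sigma'}\neq0$.
Moreover $|Qa|=O(q^{\theta_0})$, and therefore
\begin{equation}\label{eq:asymptotic}
Qa(q)=Qa+O(q^{\theta_0+\epsilon}).
\end{equation}

For $\Psi\in F_{X'}$, the scalar form $\la s,\Psi\ra$ is holomorphic and square integrable on $X'_1$, so it extends over the remaining punctures.
Its integral over $\partial X'_1$ vanishes, that is,
\[
\sum_{\theta>0}\theta q^\theta\big(\la a'_\theta(q),b_\theta\ra+\la a_\theta(q),b'_\theta\ra\big)=0.
\]
The left side is a bounded linear function of $Qa(q)$.
Divide by $q^{\theta_0}$, let $q\to0$, and use \eqref{eq:asymptotic} to obtain \eqref{eq:relation}.
\end{proof}

\section{Parahoric bundles}\label{sec:parahoric}

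In this section $K$ is simple.
We attach a weight to each puncture of $X'$: the weight of $\CC_i$ at the original punctures, an interior point $\mu$ of the alcove at $p$, and $\mu^*$ at $p'$.

\subsection{The moduli stack}

The loop algebra $\g((z))$ is graded by the affine roots $\beta$, real and imaginary, with root spaces $\hat\g_\beta$.
A weight $\lambda$ assigns the order $\beta(\lambda)$ to $\hat\g_\beta$.
The elements of nonnegative order form the Lie algebra of a parahoric subgroup of $G((z))$.
This subgroup preserves the filtration by order, and depends only on the face of the alcove containing $\lambda$.
For interior weights it is the Iwahori subgroup.

Let $\B$ be the stack of parahoric $G$-bundles of these types on the compactification of $X'$.
It does not depend on $\mu$.
If $X'$ is disconnected, $\B$ is the product of the stacks of the two components.
Let $\B^\circ$ be the open substack where $H^0(\ad E)=0$.
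We need three standard facts.

\smallskip
(B1) The stack $\B$ is smooth and irreducible \cite{He10}, and it varies in a smooth family with $X'$.
A bundle $E\in\B^\circ$ has a versal deformation $\UU$, which is a complex manifold \'etale over $\B$.
By Serre duality, $T_E^*\UU$ consists of the holomorphic $\ad E$-valued forms that near each puncture are $\psi\,dz/z$ with $\psi$ of positive order \cite{BKV19}.

\smallskip
(B2) A flat $K$-bundle on $X'$ with the given weights defines a point $E\in\B$ \cite{MS80,BS15,BGM20}.
Sections of order $\theta$ have norm comparable to $|z|^\theta$, so the cotangent space at $E$ is $F_{X'}$, and the two notions of order agree.
The space $H^0(\ad E)$ consists of the flat sections; suppose it is zero.
Let $N$ be a small real analytic family of such flat bundles through $E$, with tangent space $\Hp(\Sigma',\fk_\rho)$.
Then the classifying map $N\to\UU$ is a local diffeomorphism.
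Indeed, complexifying the family shows that this map is analytic.
Its derivative sends $u'$ to the functional $\Psi\mapsto\int\la\Psi\wedge u'\ra$, and is an isomorphism by the Hodge decomposition.

\smallskip
(B3) Let $\widehat\UU\to\UU$ be the principal Iwahori bundle of trivializations on the formal disc at $p$.
Regluing gives an action of $\g((z))$ on $\widehat\UU$ by holomorphic vector fields; see \cite[Chapter~18]{FB04} and \cite{He10}.
The image in $T_E\UU$ of the field of $\xi$ is $\Psi\mapsto\Res_p\la\xi,\Psi\ra$.
Here $\widehat\UU$ is a projective limit of manifolds, and the fields act as derivations on smooth functions that come from a finite level.

\subsection{Hecke modifications}

Call $\mu$ \emph{generic} if $1,\alpha_1(\mu),\dots,\alpha_r(\mu)$ are linearly independent over $\Q$.
Distinct affine roots then take distinct values at $\mu$.

\begin{lem}\label{lem:simple}
Let $\mu$ be generic, and let $H'=\{f=0\}$ be a hypersurface in $\UU$.
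Let $\theta_0$ be the least order at $p$ of the covectors $\partial f$ at points of $H'$, and suppose it is finite.
Then $\theta_0=\alpha_i(\mu)$ for some $i\in\{0,\dots,r\}$.
\end{lem}

\begin{proof}
We have $\theta_0=\beta_0(\mu)$ for a unique positive affine root $\beta_0$.
Let $\beta$ be a positive affine root with $\beta(\mu)<\theta_0$.
By (B3), the real vector field of any $\xi\in\hat\g_{-\beta}$ annihilates $f$ along the preimage of $H'$ in $\widehat\UU$.
So it is tangent to this preimage, and the same is true of brackets of such fields.

The sum of the negative affine root spaces is generated by the $\hat\g_{-\alpha_i}$.
If $\beta_0$ is not simple, then $\hat\g_{-\beta_0}$ is therefore spanned by such brackets.
In that case $\Res_p\la\xi,\partial f\ra=0$ along $H'$ for all $\xi\in\hat\g_{-\beta_0}$.
So $\partial f$ has order greater than $\theta_0$ at every point of $H'$, a contradiction.
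\end{proof}

Expand a covector at $p$ as $\Psi=\sum_{\beta>0}\Psi_\beta\,dz/z$ with $\Psi_\beta\in\hat\g_\beta$.
A change of trivialization multiplies $\Psi_{\alpha_i}$ by a nonzero scalar.
So $\Psi\mapsto\Psi_{\alpha_i}$ is a homomorphism from the cotangent bundle of $\B^\circ$ to a line bundle.
Call the pair $(p,i)$ \emph{active} if this homomorphism is not identically zero.
Define activity at $p'$ in the same way.

\begin{lem}\label{lem:active}
Suppose that $g\geq1$ or $r\geq2$.
Then $X'$ can be chosen so that, for every $i$, the pair $(p,i)$ is active if and only if $(p',i^*)$ is active.
\end{lem}

\begin{proof}
Suppose first that $g\geq1$, so that $X'$ is connected.
By (B1), the curves $X'$ on which a given pair is active form a Zariski open subset of the irreducible moduli space of $(n+2)$-pointed curves of genus $g-1$.
Exchanging the labels $p$ and $p'$ interchanges the subsets for $(p,i)$ and $(p',i)$.
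So both are empty or both are dense.
Choose $X'$ in all the nonempty subsets.
Then $(p,i)$ is active if and only if $(p',i)$ is.

Let $\zeta$ lie in the center of $G$.
There is a flat bundle on $X'$, with structure group the center, whose holonomy is $\zeta$ at $p'$, $\zeta^{-1}$ at $p$, and trivial at the other punctures.
Twisting by it is an automorphism of $\B$: it is the Hecke modification at $p$ and $p'$ by elements of the adjoint loop group that normalize the Iwahori subgroup.
It leaves the adjoint bundle unchanged, and relabels the simple roots at $p'$ through the action of the center on the extended Dynkin diagram.
So activity at $p'$ is constant on the orbits of the center.

It remains to see that $i$ and $i^*$ lie in the same orbit.
The involution $*$ is trivial except in types $A_r$, $D_{2k+1}$ and $E_6$.
In type $A_r$ the center is transitive on the nodes.
In type $D_{2k+1}$ the involution moves only the two spin nodes, and the center is transitive on the four end nodes.
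In type $E_6$ the involution exchanges two of the three arms, which the center permutes cyclically.

Now suppose that $g=0$ and $r\geq2$.
We show that every pair is active; by symmetry it suffices to treat $p$.
The component containing $p$ is a sphere with punctures $p=0$, $1$, $\infty$ and perhaps others, all of Iwahori type.
Let $\fh=\ft\otimes\C$, and let $\fb^\pm\supset\fh$ be the standard opposite Borel subalgebras.
Take the trivial bundle with Borel subalgebras $\fb^+,\fb,\fb^-$ at $0,1,\infty$, and any Borel subalgebras at the other punctures.
For $S\in(\fb+\fh)^\perp$, with component $S^+$ in $\fb^+$, the form
\[
\Psi=S\,\frac{dz}{z-1}-S^+\frac{dz}{z}
\]
has residues in the nilradicals, so it is a covector.
Its coefficients at $p$ are $-S_{\alpha_i}$ for $i\geq1$, and $-S_{-\vartheta}$ for $i=0$, where $\vartheta$ is the highest root.

It therefore suffices to find, for each root $\alpha$ of $\g$, a Borel subalgebra $\fb$ with
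\[
\fb\cap(\fh\oplus\g_{-\alpha})=0.
\]
For then the bundle has no infinitesimal automorphisms, and $\g_{-\alpha}\not\subset\fb+\fh$, so that $S_\alpha\neq0$ for some $S$.
Since $r\geq2$, there is a positive system in which $\alpha$ is positive and not simple.
Let $\fb_0$ be its Borel subalgebra, let $f_1,\dots,f_r$ be its negative simple root vectors, and put $x=\sum f_j$.
Modulo $\fb_0$, as $\epsilon\to0$, the image of $\fh$ under $\epsilon^{-1}\Ad\exp(-\epsilon x)$ converges to the span of the $f_j$, and the image of $\g_{-\alpha}$ under $\Ad\exp(-\epsilon x)$ converges to $\g_{-\alpha}$.
The limits are independent and have dimensions $r$ and $1$.
So $\fb=\Ad\exp(\epsilon x)\,\fb_0$ works for small $\epsilon\neq0$.
\end{proof}

\section{The case of $K=\SU(6)$ in genus zero}\label{sec:example}

The example below is modeled on a middle convolution \cite{Ka96} of rank three local systems on a pair of pants, with a scalar holonomy inserted at a fourth puncture.
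We verify its properties directly.
We work in $\U(6)$; multiplying the classes by suitable scalars moves them into $\SU(6)$ without changing the character variety or the action.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Split $\C^6$ into three orthogonal planes, with projections $p_1,p_2,p_3$.
Let $\Pi$ be a generic orthogonal projection of rank three.
Its compression to each plane has two distinct eigenvalues in $(0,1)$.
Only scalars commute with $\Pi,p_1,p_2,p_3$.
Indeed, the projections $\Pi$ that preserve some splitting into subspaces of dimensions $m\leq3$ and $6-m$, invariant under all $p_j$, form a set of codimension at least $4m-m^2>0$.

Put $S=1+\Pi$, and define
\[
A_j=S^{1/2}p_jS^{1/2}\quad(j=1,2,3),\qquad A_4=-S.
\]
These Hermitian matrices sum to zero, and only scalars commute with all of them.
For $j\leq3$, the matrix $A_j$ has a kernel of dimension four and two distinct eigenvalues in $(1,2)$.
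The map
\[
(t,k_1,\dots,k_4)\longmapsto t^{-1}\log\prod_{j=1}^4\exp(\sqrt{-1}\,t\,k_jA_jk_j^{-1})\in\mathfrak{su}(6)
\]
extends smoothly to $t=0$.
At $t=0$ and $k_j=1$ it vanishes, and it is a submersion in the variables $k_j$.
Let $\CC_j$ be the class of $\exp(\sqrt{-1}\,tA_j)$, for a small $t>0$.
By the implicit function theorem there is an irreducible solution of $c_1c_2c_3c_4=1$ with $c_j\in\CC_j$.
The eigenvalue multiplicities are $(4,1,1)$ for $j\leq3$ and $(3,3)$ for $j=4$.
So each class has dimension $18$, and $\dim M=4\cdot18-2\cdot35=2$.

Now take any solution, and put $c=c_1c_2=(c_3c_4)^{-1}$.
The fixed space of $c$ has dimension at least two.
The fixed space of $c_3$ meets each eigenspace of $c_4$ in at least a line.
Choose one such line in each.
On these lines $c$ acts by the eigenvalues of $c_4^{-1}$, which differ from $1$.
Let $W$ be their orthogonal complement.

On the four-dimensional space $W$, the classes of $c$, $c_3$ and $c_4$ have dimensions at most $10$, $10$ and $8$.
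As $28<2\dim\SU(4)$, formula \eqref{eq:dim} shows that the triple $(c,c_3,c_4)$ is reducible on $W$.
Write $W=W_1\oplus W_2$ with both summands invariant and nonzero.
The matrices $c_3$ and $c_4^{-1}$ have no common eigenvalue, so $c$ is nontrivial on each $W_k$.
It has at most two eigenvalues other than $1$ on $W$, hence exactly one on each $W_k$.
That eigenvalue equals $\det(c_3c_4|_{W_k})^{-1}$, which lies in a fixed finite set.
Since $M$ is connected, the conjugacy class of $c$ is constant on $M$.

Let $\gamma$ be the curve with holonomy $c$.
Every tangent vector to $M^\circ$ restricts to zero on $\gamma$, so all twist classes vanish by \eqref{eq:dual}.
Write $c=\exp\xi$ with $\xi$ in the center of the Lie algebra of its centralizer.
The path $[\rho^{\exp s\xi}]$ has zero velocity, so $\tau_\gamma$ acts trivially on $M^\circ$, and hence on $M$.
The same argument applies to the curve with holonomy $c_2c_3=(c_4c_1)^{-1}$.
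These two twists generate $\Gamma$ modulo boundary twists.
\end{proof}

\section{Ergodicity}\label{sec:erg}

\subsection{Hypersurfaces with rigid characteristic vectors}

\begin{prop}\label{prop:local}
Assume \textup{(H)}.
No hypersurface in $M^\circ$ has all of its characteristic vectors rigid.
\end{prop}

\begin{proof}
Suppose that $H=\{f=0\}$ is such a hypersurface, and put $u=\Ham(f)$.
We shrink $H$ freely.

The Hodge decomposition respects the simple factors of $\fk$, so each component of a rigid class is rigid.
Choose a factor in which $u$ has a nonzero component at some point, and intersect $H$ with the slice through that point.
This reduces us to the case that $K$ is simple.

By Proposition~\ref{prop:neck}, $u|_\gamma=0$ for all $\gamma\in\Scal$.
If $g=0$ and $K=\SU(2)$, then $u$ annihilates the differentials of the traces of all simple closed curves.
These span the cotangent space \cite[Theorem~2.1 and Lemma~3.1]{GX11}, a contradiction.
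So we may assume that $g\geq1$ or $r\geq2$.
Fix $\gamma\in\Scal$, and choose $X'$ as in Lemma~\ref{lem:active}.

By Proposition~\ref{prop:neck} and \eqref{eq:MV}, $u$ is never a twist class.
Corollary~\ref{cor:regular} and Lemma~\ref{lem:free} therefore allow us to assume that $H\subset M'_\gamma$.
By \eqref{eq:dual}, $df$ is not a linear combination of the components of $d\mu$, so $\mu|_H$ is a submersion.
Choose a point of $H$ at which $\mu$ is generic.

In the fiber of $\mu$ through this point, let $N$ be a small analytic transversal to the $T$-orbit.
Restriction identifies its tangent spaces with $\Hp(\Sigma',\fk_\rho)$.
By (B2) we may identify $N$ with a versal deformation $\UU$.
Along $H':=H\cap N$, write $u|_{\Sigma'}=[\Phi+\overline\Phi]$ as in Proposition~\ref{prop:neck}.
Since $u|_\gamma=0$, the class $u$ has a representative supported in the interior of $\Sigma'$.
So for $u'$ tangent to $N$,
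\[
df(u')=\pm\omega(u,u')=\pm2\operatorname{Re}\int_{X'}\la\Phi\wedge u'\ra .
\]
Hence $H'$ is a hypersurface in $\UU$, and along it $\partial f$ is a nonzero constant multiple of $\Phi$.

Let $\theta_0$ be the least order of $\Phi$ at $p$ or $p'$, over all points of $H'$.
Exchanging $p$ and $p'$ if necessary, we may assume it is attained at $p$.
After shrinking, $a_{\theta_0}\neq0$ throughout $H'$.
By Lemma~\ref{lem:simple}, $\theta_0=\alpha_i(\mu)$ for some $i$.
In particular, $(p,i)$ is active.

As $\mu$ is generic, $V_{\theta_0}$ and $V_{-\theta_0}$ are dual lines.
Taking $\Psi=\Phi$ in \eqref{eq:relation} gives $2\la a_{\theta_0},a'_{\theta_0}\ra=0$, so $a'_{\theta_0}=0$.
Then \eqref{eq:relation} gives $b'_{\theta_0}=0$ for every $\Psi$, at every point of $H'$.
Since $\theta_0=\alpha_{i^*}(\mu^*)$, this says that the homomorphism attached to $(p',i^*)$ vanishes along $H'$.
It is holomorphic and $H'$ has real codimension one, so it vanishes on an open subset of $\UU$.
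As $\B$ is irreducible, it vanishes identically.
Thus $(p',i^*)$ is not active, contradicting Lemma~\ref{lem:active}.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Under (H), the theorem follows from Propositions~\ref{prop:hypersurface}, \ref{prop:rigid} and~\ref{prop:local}.
We reduce to (H) by induction on $\dim K$.
Ergodicity passes along a $\Gamma$-equivariant semialgebraic surjection with finite fibers, because such a map preserves dimension and sends null sets to null sets.

Choose a finite cover $T_0\times K'\to K$, with $T_0$ a torus and $K'$ simply connected.
Since $\pi$ is free, every representation lifts.
Two lifts differ by a homomorphism from $\pi$ to the central kernel.
So the images in $\M_\CC(K)$ of the finitely many lifted character varieties are pairwise equal or disjoint.
These varieties are connected, so their images are the components of $\M_\CC(K)$.
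Regular classes lift to regular classes. We may thus assume $K=T_0\times K'$.

The character variety of $T_0$, if nonempty, is a torsor under $T_0^{2g}$.
The group $\Gamma$ acts on it by affine maps, with linear part given by the action on the homology of the closed surface.
Every nontrivial character of $T_0^{2g}$ has an infinite orbit.
Expand an invariant $L^2$ function on the product in these characters.
The $L^2$ norms of its coefficients are constant along orbits and square summable, so only the trivial character occurs.
We may thus assume that $K$ is simply connected.

Suppose that $M$ contains no irreducible representation.
Let $S\neq1$ be a maximal torus in the centralizer of a representation in $M^\circ$.
The centralizer $L$ of $S$ is a proper connected subgroup of $K$, and $\CC_i\cap L$ is a finite union of $L$-classes.
If $\CC_i$ is regular, so are these.
The centralizers of points of $M^\circ$ are all conjugate, so by the slice theorem paths in $M^\circ$ lift to paths of representations into $L$.
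Since $M^\circ$ is connected and dense, one component of one relative $L$-character variety maps onto $M$.
This map has finite fibers, because the maximal torus of the centralizer of a representation receives only finitely many embeddings of $S$ that are conjugate in $K$ to the inclusion.
The inductive hypothesis for $L$ now gives the result.

Finally, if $M$ contains an irreducible representation, then so does each factor $M_j$.
The factors of dimension zero are single points and can be discarded.
What remains is a point or satisfies (H).
\end{proof}

\end{document}
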